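# Improved hardness for colouring graphs of slowly growing chromatic number

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove new hardness results for approximate graph colouring when the number of colours grows with the number $N$ of vertices.

First, we show that it is quasi-NP-hard to colour $(\log\log N)^{4+\varepsilon}$-colourable graphs with $2^{(\log N)^{1/2-\varepsilon}}$ colours. This holds even for graphs of fractional chromatic number at most $2+\varepsilon$, and even if we only ask for one independent set of the corresponding density. Wrochna and Živný proved hardness of colouring $k$-colourable graphs with $\binom{k}{\lfloor k/2\rfloor}-1$ colours for constant $k$. Their gap therefore persists for $k$ up to $(\log N)^{1/2-\varepsilon}$, and it can be made doubly exponential for $k$ up to a power of $\log\log N$.

Second, we show that the chromatic number and the clique number are hard to approximate within $N/2^{(\log N)^{2/3+\varepsilon}}$ under randomised quasi-polynomial reductions. This improves the exponent $3/4$ of Khot and Ponnuswami.

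Both results come from one reduction from Label Cover. Its analysis uses a stationary Markov process on a torus in place of the usual junta theorems and invariance principles.

## 1 Introduction

A $k$-colouring of a graph $G$ partitions its vertices into $k$ independent sets. The chromatic number $\chi(G)$ is the least $k$ for which such a partition exists, and computing it is NP-hard [Kar72]. In *approximate graph colouring*, the input is promised to be $k$-colourable and we may use $c\ge k$ colours.

For constant $k$ and $c$, the problem is now known to be NP-hard whenever $3\le k\le c$ [FMW26, Ope26a]. The algorithms are nevertheless far from the lower bounds. The best one we know of for $k=3$ uses $O(N^{0.1537})$ colours on $N$-vertex graphs [DKYY26]. The remaining question is how fast $c$ can grow with $N$ while the problem stays hard. We address it for promises $k$ that grow very slowly.

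### 1.1 Prior and related work

For large constant $k$, NP-hardness was shown for $c=k^{\Omega(\log k)}$ by Khot [Kho01] and for $c=2^{\Omega(k^{1/3})}$ by Huang [Hua13]. Bulín, Krokhin, and Opršal obtained $c=2k-1$ for all $k\ge3$ [BKO19]. Wrochna and Živný [WZ20] used the arc digraph to raise Huang's bound to $c=\binom{k}{\lfloor k/2\rfloor}-1$ for all $k\ge4$. That method cannot yield many colours, since the arc digraph of an $N$-vertex graph is always $O(\log N)$-colourable.

In 2026, Fei, Minzer, and Wang [FMW26] proved the 4-to-1 Conjecture with perfect completeness. By earlier reductions [DMR09, GS20], this settles all constants $3\le k\le c$. They note that, under stronger assumptions, their method lets $c$ grow like an iterated logarithm. OpenAI proved that independent sets of any constant density are NP-hard to find in 3-colourable graphs [Ope26a], and also in graphs that have an independent set of density $1/2-\varepsilon$ [Ope26b].

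Dinur and Shinkar obtained a polylogarithmic $c$ from a strong quantitative form of the 2-to-1 Conjecture [DS10]. Bounds of the form $c=2^{(\log N)^{\Omega(1)}}$ are known for hypergraphs [KS17]. We know of no earlier bound of this form for graphs of polylogarithmic chromatic number.

For much larger promises, it is NP-hard to colour $N^{\varepsilon}$-colourable graphs with $N^{1-\varepsilon}$ colours [FK98, Zuc07]. Under randomised quasi-polynomial reductions, Khot and Ponnuswami [KP06] showed that the chromatic number and the clique number are hard to approximate within $N/2^{(\log N)^{3/4+\varepsilon}}$. This is the best previous bound we are aware of.

## 2 Results

We write $\alpha(G)$ for the independence number. The fractional chromatic number $\chi_f(G)$ is the least $x$ such that some random independent set contains each vertex with probability at least $1/x$. Thus $N/\alpha(G)\le\chi_f(G)\le\chi(G)$. We write $[m]=\{1,\dots,m\}$, and $\log$ is the base-2 logarithm.

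**Definition 2.1.** A promise problem is *quasi-NP-hard* if 3-SAT reduces to it in deterministic time $2^{(\log n)^{O(1)}}$.

All our results follow from the next theorem. The notation $\tilde O$ hides factors polylogarithmic in $s$, and implicit constants may depend on $\varepsilon$.

**Theorem 2.2.** *For every $\varepsilon>0$ there is a deterministic algorithm with the following property. Given a 3-CNF formula $\varphi$ of size $n$ and a sufficiently large integer $s$, it runs in time $2^{\tilde O(s^2+s\log n)}$ and outputs a graph $G$ such that:*

- *if $\varphi$ is satisfiable, then $\chi(G)=O(\log^4 s\,\log\log s)$ and $\chi_f(G)\le 2+\varepsilon$;*
- *if $\varphi$ is unsatisfiable, then $\alpha(G)<2^{-s}|V(G)|$.*

### 2.1 A doubly exponential gap

**Theorem 2.3 (Main Result #1).** *For every $\varepsilon\in(0,1/2)$, it is quasi-NP-hard to distinguish $N$-vertex graphs $G$ with*
$$\chi(G)\le(\log\log N)^{4+\varepsilon}\quad\text{and}\quad\chi_f(G)\le2+\varepsilon$$
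*from those with $\alpha(G)\le N/2^{(\log N)^{1/2-\varepsilon}}$.*

The following form is easier to compare with [WZ20].

**Corollary 2.4.** *There is a constant $k_0$ such that the following holds for every $\varepsilon\in(0,1/2)$. Let $k=k(N)\ge k_0$ be computable in time $N^{O(1)}$, and put*
$$s=\Big\lfloor\min\big\{2^{k^{1/5}},\,(\log N)^{1/2-\varepsilon}\big\}\Big\rfloor .$$
*Then it is quasi-NP-hard to distinguish $k$-colourable $N$-vertex graphs from those that are not $2^s$-colourable.*

In particular, colouring $k$-colourable graphs with $2^k>\binom{k}{\lfloor k/2\rfloor}$ colours is hard throughout the range $k_0\le k\le(\log N)^{1/2-\varepsilon}$. Such a statement can only make sense for $k<\log N$. For constant $k$, the corollary is weaker than the results of [FMW26, Ope26a]; the improvement is for growing $k$.

### 2.2 Graphs without a promise

**Theorem 2.5 (Main Result #2).** *For every $\varepsilon>0$, 3-SAT reduces in randomised quasi-polynomial time to distinguishing $N$-vertex graphs with $\chi(G)\le2^{(\log N)^{2/3+\varepsilon}}$ from those with $\alpha(G)\le2^{(\log N)^{2/3+\varepsilon}}$.*

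Consequently, unless NP has randomised quasi-polynomial algorithms, the chromatic, independence, and clique numbers cannot be approximated within $N/2^{(\log N)^{2/3+\varepsilon}}$ in polynomial time, for any $\varepsilon>0$.

### 2.3 Methodology – stationary rotations

A vertex of our graph has $m=\Theta(\log^4s)$ *positions*. Every two positions share a Label Cover constraint, and each position has a table that assigns a point of the circle to each of its labels. An edge forgets a set $K$ of positions. It rotates the other tables by half a turn, up to a small total lag on every consistent choice of labels. The set $K$ comes from a fixed list of $s^2$ sets. The honest colouring is a majority vote, which tolerates all these sets at once because of Gaussian tail bounds.

For soundness, we run a Markov process that rotates the tables while staying near a given set of density $2^{-s}$. The set can slow down only $\tilde O(s)$ labels at a time. If many slow labels are mutually consistent, then Label Cover soundness forces most of them to depend on many positions. A typical $K$ meets all these dependencies, and forgetting $K$ removes the obstruction.

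Several ingredients come from earlier work.

- Placing a constraint on each pair of positions, quantifying over consistent labels, and studying the distance to an independent set follow the Vertex Cover reduction of [Ope26b].
- Circle-valued tables and half-turns appear in [Ope26a], and go back to the topological view of [KO19, WZ20].
- Colouring by signed sums is used for generalised Kneser graphs in [BCK19].
- Replacing the long code by a shorter one is the idea of [BGH+15]. Ours is built from the standard link between lossless expanders and list recovery [GUV09].
- Our smoothing is the exponential mechanism [MT07], and our process is inspired by non-reversible samplers such as the zig-zag process [BFR19].

To our knowledge, the use of the list of forgotten sets and the soundness argument are new.

## 3 The construction

Fix $0<\varepsilon\le1$ and let $s$ be sufficiently large in terms of $\varepsilon$. Put
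$$\gamma=\varepsilon/18,\qquad b=\lceil6\gamma^{-2}\log s\rceil,\qquad w=3b\lceil\log s\rceil,\qquad t=2w+10 .$$
Let $m$ be the least multiple of $b$ with $\gamma\sqrt m\ge\pi(t+1)$. Then $m=\Theta(\log^4s)$. We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|x\|$ is the distance from $x\in\mathbb T$ to $0$.

### 3.1 The target graph

**Lemma 3.1.** *There is a list $\mathcal K$ of $s^2$ subsets of $[m]$, each of size at most $m/b$, such that every $J\subseteq[m]$ with $|J|\ge w$ is disjoint from fewer than $m$ of them. It can be found in time $2^{\tilde O(s^2)}$.*

*Proof.* Form each set from $m/b$ independent uniform elements of $[m]$. A given $J$ is disjoint from one such set with probability at most $e^{-w/b}\le s^{-3}$. It is therefore disjoint from $m$ of them with probability at most $(s^2\cdot s^{-3})^m=s^{-m}$. A union bound over at most $2^m$ sets $J$ shows that the list exists, and exhaustive search finds it. ∎

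For $\tau>0$, let $H_\tau$ be the graph on $\mathbb T^m$ in which $x$ and $x'$ are adjacent if
$$\sum_{j\notin K}\|x_j-x'_j-\tfrac12\|\le\tau\qquad\text{for some }K\in\mathcal K .$$

**Lemma 3.2.** *The graph $H_t$ has a homomorphism to a finite loopless graph $H$ with $\chi(H)\le\lceil3m\ln m\rceil$ and $\chi_f(H)\le2+\varepsilon$.*

*Proof.* Round every coordinate to the nearest multiple of $1/m$. This moves a point by at most $1/2$ in total. It therefore maps $H_t$ to the subgraph $H$ of $H_{t+1}$ induced by the $m^m$ grid points.

For $\theta\in\mathbb T^m$, let
$$C_\theta=\Big\{x:\ \sum_{j\notin K}\cos2\pi(x_j-\theta_j)>\pi(t+1)\text{ for all }K\in\mathcal K\Big\}.$$
We have $\cos2\pi(x_j-\theta_j)+\cos2\pi(x'_j-\theta_j)\le2\pi\|x_j-x'_j-\frac12\|$. Hence $C_\theta$ contains no edge or loop of $H_{t+1}$.

Fix $x$ and choose $\theta$ uniformly. The variables $\xi_j=\cos2\pi(x_j-\theta_j)$ are independent and identically distributed in $[-1,1]$, with mean $0$ and variance $1/2$. By the central limit theorem, $\sum_j\xi_j>2\gamma\sqrt m$ with probability at least $\frac12-2\gamma$. By Hoeffding's inequality, each $K\in\mathcal K$ satisfies
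$$\Pr\Big[\sum_{j\in K}\xi_j>\gamma\sqrt m\Big]\le e^{-\gamma^2b/2}\le s^{-3}.$$
Since $\gamma\sqrt m\ge\pi(t+1)$, we get
$$\Pr[x\in C_\theta]\ge\tfrac12-2\gamma-\tfrac1s\ge\tfrac12-3\gamma\ge\tfrac1{2+\varepsilon}\ge\tfrac13 .$$
Thus $\chi_f(H)\le2+\varepsilon$. Finally, $m^m(2/3)^{3m\ln m}<1$, so some $\lceil3m\ln m\rceil$ of the sets $C_\theta$ cover $H$. ∎

### 3.2 Label Cover and a short code

A *Label Cover* instance consists of a bipartite multigraph with edge set $E$, an alphabet $\Gamma$, and a relation $\Phi_e\subseteq\Gamma\times\Gamma$ for each $e\in E$. A labelling of the vertices by $\Gamma$ satisfies $e$ if the labels of its left and right ends form a pair in $\Phi_e$. The only hardness result we need is the following consequence of the PCP theorem and parallel repetition.

**Theorem 3.3 ([AS98, ALMSS98, Raz98]).** *Given a 3-CNF formula $\varphi$ of size $n\ge 2$ and an integer $\lambda\ge1$, one can construct in time $n^{O(\lambda)}$ a Label Cover instance with $2\le|\Gamma|\le2^{O(\lambda)}$ and the following properties. If $\varphi$ is satisfiable, then some labelling satisfies every edge. Otherwise, every labelling satisfies at most a $2^{-\lambda}$ fraction of the edges.*

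We apply it with $\lambda=17s$. Let $\Sigma=\Gamma^m$, and put
$$L=2m^3s,\qquad R=24mL,\qquad I=8m\lceil\log|\Sigma|\rceil .$$
Each of $L$, $R$, and $I$ is $\tilde O(s)$.

**Lemma 3.4.** *One can find, in time $2^{\tilde O(s^2)}$, maps $c_1,\dots,c_I\colon\Sigma\to[R]$ with the following property. For every $d\colon[I]\times[R]\to[0,1]$ whose values sum to at most $m^2sI$, fewer than $L$ elements $a\in\Sigma$ satisfy*
$$\frac1I\sum_{i}d(i,c_i(a))\ge\frac1m .$$

*Proof.* For a set $B\subseteq\Sigma$ of size $L$, list the $LI$ pairs $(i,c_i(a))$ with $i\in[I]$ and $a\in B$. Call an entry a *repeat* if it equals an earlier entry. Let $\rho=LI/(4m)$. If $B$ has fewer than $\rho$ repeats, then
$$\sum_{a\in B}\sum_id(i,c_i(a))\le m^2sI+\rho=\frac{3LI}{4m}<\frac{LI}m .$$
It therefore suffices that every such $B$ has fewer than $\rho$ repeats.

Choose the maps uniformly at random. Given the earlier entries, each entry is a repeat with probability at most $L/R$. Hence $B$ has at least $\rho$ repeats with probability at most
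$$\binom{LI}{\rho}(L/R)^\rho\le(4emL/R)^\rho\le2^{-\rho}\le|\Sigma|^{-2L}.$$
There are at most $|\Sigma|^L$ sets $B$, so the expected number of failing sets is below $1$.

We fix the values $c_i(a)$ one at a time by the method of conditional expectations. Each conditional expectation can be computed by enumerating $R^{LI}$ outcomes for each $B$. This takes time $2^{\tilde O(s^2)}$ in total. ∎

### 3.3 The reduction

**Contexts.** A *context* is a tuple $U=(e_{jl})_{1\le j<l\le m}$ of edges from $E$. The left end of $e_{jl}$ *belongs to* position $j$, and its right end belongs to position $l$. A *label* for position $j$ is an element $a\in\Sigma$. We think of its component $a(l)$ as labelling the vertex that belongs to $j$ in the pair $\{j,l\}$; the component $a(j)$ is unused. For $j<l$, labels $a$ for $j$ and $a'$ for $l$ are *compatible* if $(a(l),a'(j))\in\Phi_{e_{jl}}$.

For $K\subseteq[m]$, write $U\equiv_KU'$ if both of the following hold:

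- the same vertices belong to each position outside $K$, pair by pair;
- $e_{jl}=e'_{jl}$ whenever $j,l\notin K$.

This is an equivalence relation, and it becomes coarser as $K$ grows. A tuple $(a_j)_{j\notin K}$ of labels is *consistent* if its members are pairwise compatible. Consistency depends only on the $\equiv_K$-class of the context.

**Tables.** Let $Y=\mathbb T^{[m]\times[I]\times[R]}$. For $y\in Y$, a position $j$, and a label $a$, put
$$y_j[a]=\sum_{i\in[I]}y_{j,i,c_i(a)}\in\mathbb T .$$
Let $Y_0\subseteq Y$ consist of the points all of whose coordinates are multiples of $1/(mI)$.

**The graph.** The vertices of $G$ are the pairs $(U,y)$, where $U$ is a context and $y\in Y_0$. Vertices $(U,y)$ and $(U',y')$ are adjacent if there is $K\in\mathcal K$ such that $U\equiv_KU'$ and
$$\sum_{j\notin K}\big\|y_j[a_j]-y'_j[a_j]-\tfrac12\big\|\le t\qquad\text{for every consistent }(a_j)_{j\notin K}. \tag{1}$$

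There are $|E|^{\binom m2}(mI)^{mIR}=2^{\tilde O(s^2+s\log n)}$ vertices. Adjacency can be tested by enumerating at most $s^2|\Sigma|^m=2^{\tilde O(s)}$ sets and tuples. So $G$ can be built within the time bound of Theorem 2.2.

**Lemma 3.5.** *If $\varphi$ is satisfiable, then $G$ has a homomorphism to $H_t$.*

*Proof.* Take a labelling that satisfies every edge. In a context $U$, let $a_j^U$ list the labels of the vertices that belong to $j$, with a fixed symbol in the unused component. Map $(U,y)$ to $(y_j[a_j^U])_{j\in[m]}$.

If $U\equiv_KU'$, then $a_j^U=a_j^{U'}$ for all $j\notin K$, and these labels form a consistent tuple. By (1), edges are mapped to edges. ∎

## 4 Soundness

This section proves the following statement.

**Proposition 4.1.** *If $\varphi$ is unsatisfiable, then every set $A\subseteq V(G)$ of density at least $2^{-s}$ contains two adjacent, possibly equal, vertices.*

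Fix such $\varphi$ and $A$. A *state* is a pair $(U,y)$, where $U$ is a context and $y$ is any point of $Y$. Unless another measure is indicated, $U$ is uniform and $y$ has Haar measure.

### 4.1 Smoothing

Define a metric on $Y$ by
$$\operatorname{dist}(y,y')=\sum_{j,i}\max_{r}\|y_{j,i,r}-y'_{j,i,r}\| .$$
For any labels $a_1,\dots,a_m$, we have
$$\sum_j\|y_j[a_j]-y'_j[a_j]\|\le\operatorname{dist}(y,y'). \tag{2}$$

Let $A_U=\{y:(U,y)\in A\}$. With the convention that the distance to the empty set is infinite, put
$$h(U,y)=\min\{3,\operatorname{dist}(y,A_U)\},\qquad f(U,y)=2^{-2s\,h(U,y)} .$$
Thus $2^{-6s}\le f\le1$. Let $\nu$ be the probability measure on states with density $f/\mathbb Ef$.

Rounding a point to $Y_0$ moves it by at most $1/2$. Hence $h\le1/2$ on a set of measure at least $2^{-s}$, and so $\mathbb Ef\ge2^{-2s}$. It follows that
$$\nu\text{ has density at most }2^{2s},\qquad\text{and}\qquad\nu(h>2)\le2^{-2s}. \tag{3}$$

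For a coordinate $z=(j,i,r)$, let $f^z(U,y)$ be the minimum of $f(U,y')$ over all $y'$ that agree with $y$ outside $z$. The function $f^z$ does not depend on $y_z$. The *drag* of $z$ at the state $(U,y)$ is
$$d_z(U,y)=1-\frac{f^z(U,y)}{f(U,y)}\in[0,1].$$

**Lemma 4.2.** *We have $\mathbb E_\nu\sum_zd_z\le msI$.*

*Proof.* Fix $j$ and $i$. The function $h(U,\cdot)$ is 1-Lipschitz for $\operatorname{dist}$, so it is differentiable almost everywhere. Moving all the coordinates $(j,i,r)$, $r\in[R]$, at unit speed in arbitrary directions is a motion of unit speed for $\operatorname{dist}$. Therefore, almost everywhere,
$$\sum_r|\partial_{j,i,r}f|\le2sf .$$

The oscillation of a Lipschitz function on a circle is at most half the integral of the absolute value of its derivative. Applied to the coordinate $z$, this gives $\mathbb E(f-f^z)\le\frac12\mathbb E|\partial_zf|$. Hence
$$\sum_r\mathbb E_\nu d_{j,i,r}=\frac{\sum_r\mathbb E(f-f^{(j,i,r)})}{\mathbb Ef}\le s .$$
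Now sum over $j$ and $i$. ∎

### 4.2 Slow labels and their dependencies

The *drag of a label* $a$ for position $j$ is
$$d_j[a]=\frac1I\sum_id_{j,i,c_i(a)}\in[0,1].$$
Call a state *overloaded* if $\sum_zd_z>m^2sI$. By Lemma 4.2, this has $\nu$-probability at most $1/m$.

At a state that is not overloaded, define the set of *slow* labels for $j$ by
$$\mathcal L_j(U,y)=\{a\in\Sigma:\ d_j[a]\ge1/m\}.$$
At an overloaded state, put $\mathcal L_j(U,y)=\emptyset$. By Lemma 3.4, we always have $|\mathcal L_j(U,y)|<L$.

Let $\beta=2^{-7s}$ and $l\ne j$. We say that a slow label $a\in\mathcal L_j(U,y)$ *depends on $l$* if $a\in\mathcal L_j(U',y)$ holds for less than a $\beta$ fraction of the contexts $U'\equiv_{\{l\}}U$.

The next lemma is the only place where we use that $\varphi$ is unsatisfiable.

**Lemma 4.3.** *The following holds with $\nu$-probability at least $1-1/m$. Whenever $j<l$ and the labels $a\in\mathcal L_j$ and $a'\in\mathcal L_l$ are compatible, $a$ depends on $l$ or $a'$ depends on $j$.*

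*Proof.* Fix $j<l$, the point $y$, and all edges of the context except $e_{jl}$. Let $u$ and $v$ be the left and right ends of $e_{jl}$.

The $\equiv_{\{l\}}$-class of $U$ is then determined by $u$. Let $P_u$ be the set of labels that are slow for $j$ in at least a $\beta$ fraction of the contexts in this class. Then $|P_u|\le L/\beta$, and $P_u$ contains every slow label for $j$ that does not depend on $l$. Define $P_v$ in the same way, with $j$ and $l$ exchanged.

We now label the Label Cover instance at random. Each left vertex $u$ receives $a(l)$ for a uniform $a\in P_u$. Each right vertex $v$ receives $a'(j)$ for a uniform $a'\in P_v$. If the relevant set is empty, the choice is arbitrary.

An edge $e_{jl}$ for which $P_u\times P_v$ contains a compatible pair is satisfied with probability at least $(\beta/L)^2$. By Theorem 3.3, such edges form at most a $(L/\beta)^22^{-17s}$ fraction of $E$. A union bound over $j<l$, together with (3), bounds the $\nu$-probability of failure by
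$$2^{2s}m^2(L/\beta)^22^{-17s}=m^2L^22^{-s}\le1/m .\qquad∎$$

Call a slow label *broad* if it depends on at least $w$ positions. A state has at most $mL$ slow labels over all positions. Choose $K$ uniformly from $\mathcal K$. By Lemma 3.1, the probability that some broad label of a given state depends on no position in $K$ is at most
$$mL\cdot\frac m{s^2}=\frac{2m^5}s\le\frac1m .$$
By averaging, there is a single $K\in\mathcal K$ for which this event has $\nu$-probability at most $1/m$. **We fix this $K$ from now on.**

Call a state *good* if it meets all three of the following conditions:

- it is not overloaded;
- it satisfies the conclusion of Lemma 4.3;
- each of its broad labels depends on some position in $K$.

The remaining states are *bad*. They have $\nu$-measure at most $3/m$.

Let $\omega$ denote the $\equiv_K$-class of $U$. Conditionally on $(\omega,y)$, the measure $\nu$ gives each $U\in\omega$ a probability proportional to $f(U,y)$. Write $\bar d_z(\omega,y)$ and $\bar d_j[a](\omega,y)$ for the conditional expectations of $d_z$ and $d_j[a]$. Define
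$$\operatorname{lag}(\omega,y)=\max\sum_{j\notin K}\bar d_j[a_j](\omega,y),$$
where the maximum is over consistent tuples $(a_j)_{j\notin K}$. If there are none, the lag is $0$.

**Lemma 4.4.** *We have $\mathbb E_\nu\operatorname{lag}\le2w+4$.*

*Proof.* Fix $(\omega,y)$ and a consistent tuple $(a_j)_{j\notin K}$. For $j\notin K$ and $l\in K$, let $F_{jl}$ be the set of $U\in\omega$ such that $a_j$ is slow and depends on $l$ at $(U,y)$.

The class $\omega$ is a union of $\equiv_{\{l\}}$-classes. By the definition of dependence, $F_{jl}$ has density less than $\beta$ in each of them. Since $2^{-6s}\le f\le1$, we obtain
$$\nu(F_{jl}\mid\omega,y)\le2^{6s}\beta=2^{-s}. \tag{4}$$

Now suppose that $(U,y)$ is good. The labels $a_j$ that are not slow have total drag at most $1$. Let $J$ be the set of $j\notin K$ such that $a_j$ is slow and depends on no position in $K$. None of these labels is broad. Moreover, for every two members of $J$, the label of one depends on the other. Hence $\binom{|J|}2\le|J|(w-1)$, which gives $|J|\le2w-1$.

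Every drag is at most $1$, so for every $U\in\omega$, good or bad,
$$\sum_{j\notin K}d_j[a_j](U,y)\le2w+m\cdot\mathbf 1[(U,y)\text{ is bad}]+\sum_{j\notin K,\ l\in K}\mathbf 1[U\in F_{jl}].$$
Take conditional expectations and apply (4). The resulting bound does not involve the tuple, so
$$\operatorname{lag}(\omega,y)\le2w+m\,\nu(\text{bad}\mid\omega,y)+m^22^{-s}.$$
Its expectation is at most $2w+3+m^22^{-s}\le2w+4$. ∎

### 4.3 Half a turn

*Proof of Proposition 4.1.* Put $T=(mR)^2$ and $\delta=1/(2IT)$. Draw $(\omega,y^0)$ from its marginal under $\nu$. Keeping $\omega$ fixed, run the following continuous-time Markov process $(y^\tau)_{0\le\tau\le T}$. At the point $y$, each coordinate $z$ jumps by $+\delta$ at rate $1-\bar d_z(\omega,y)$.

*The process is stationary.* Let
$$g(y)=\sum_{U\in\omega}f(U,y),\qquad g^z(y)=\sum_{U\in\omega}f^z(U,y).$$
The conditional density of $y^0$ given $\omega$ is proportional to $g$, and the rate of $z$ equals $g^z/g$. Let $\mathbf e_z$ be the unit vector of the coordinate $z$. The function $g^z$ does not depend on $y_z$, so every bounded measurable $\psi$ satisfies
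$$\int g(y)\sum_z\frac{g^z(y)}{g(y)}\big(\psi(y+\delta\mathbf e_z)-\psi(y)\big)\,dy=0 .$$
As the rates are bounded, $(\omega,y^\tau)$ has the same distribution for all $\tau$.

*The tables turn.* The number of jumps of $z$ up to time $T$ equals
$$\int_0^T\big(1-\bar d_z(\omega,y^\tau)\big)\,d\tau+\mu_z ,$$
where $\mu_z$ is the final value of the compensated jump martingale. The rate is at most $1$, so $\mathbb E\mu_z^2\le T$. Since $\delta IT=1/2$, every position $j$ and label $a$ satisfy, modulo $1$,
$$y^T_j[a]-y^0_j[a]-\frac12=-\frac1{2T}\int_0^T\bar d_j[a](\omega,y^\tau)\,d\tau+\delta\sum_i\mu_{j,i,c_i(a)} .$$
Hence, simultaneously for all consistent tuples,
$$\sum_{j\notin K}\big\|y^T_j[a_j]-y^0_j[a_j]-\tfrac12\big\|\le X:=\frac1{2T}\int_0^T\operatorname{lag}(\omega,y^\tau)\,d\tau+\delta\sum_z|\mu_z| .$$
By stationarity and Lemma 4.4,
$$\mathbb EX\le(w+2)+\delta\,mIR\sqrt T\le w+3 .$$
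Thus $X\le2w+6$ with probability at least $1/2$.

*Both ends are near $A$.* Draw $U^0$ from $\nu(\,\cdot\mid\omega,y^0)$ and $U^T$ from $\nu(\,\cdot\mid\omega,y^T)$. Each of the states $(U^0,y^0)$ and $(U^T,y^T)$ has distribution $\nu$. By (3), with positive probability both have $h\le2$ and also $X\le2w+6$.

In that event there are vertices $(U^0,y)$ and $(U^T,y')$ in $A$ with $\operatorname{dist}(y,y^0)\le2$ and $\operatorname{dist}(y',y^T)\le2$. We have $U^0\equiv_KU^T$. By (2), every consistent tuple satisfies
$$\sum_{j\notin K}\big\|y_j[a_j]-y'_j[a_j]-\tfrac12\big\|\le2w+6+4=t .$$
The two vertices are therefore adjacent. ∎

## 5 Proofs of the main results

*Proof of Theorem 2.2.* We may assume $\varepsilon\le1$. Construct $G$ as in Section 3.

If $\varphi$ is satisfiable, Lemmas 3.2 and 3.5 show that $G$ is loopless, that $\chi_f(G)\le2+\varepsilon$, and that
$$\chi(G)\le\lceil3m\ln m\rceil=O(\log^4s\,\log\log s).$$

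If $G$ has a loop, then $\varphi$ is unsatisfiable. In this case we output the complete graph on $V(G)$ instead, which has more than $2^s$ vertices. If $\varphi$ is unsatisfiable and $G$ is loopless, Proposition 4.1 gives $\alpha(G)<2^{-s}|V(G)|$. ∎

*Proof of Theorem 2.3.* We may assume that $n$ is large. Apply Theorem 2.2 with $s=\lceil\log n\rceil$. The running time is $2^{(\log n)^{2+o(1)}}$, and the number $N$ of vertices satisfies $s\le\log N\le s^{2+o(1)}$. Hence $s\ge(\log N)^{1/2-\varepsilon}$, and $O(\log^4s\,\log\log s)\le(\log\log N)^{4+\varepsilon}$. ∎

*Proof of Corollary 2.4.* Put $N=2^{\lceil\log n\rceil^3}$, and compute $k$ and $s$ from $N$. If $k_0$ and $n$ are large, then $s$ is large enough for Theorem 2.2 with accuracy parameter $1$.

The resulting graph has at most $N$ vertices, because $\tilde O(s^2+s\log n)=o(\log N)$. Add isolated vertices until it has exactly $N$. If $\varphi$ is satisfiable, the chromatic number is at most $\log^5s\le k$. Otherwise it exceeds $2^s$. ∎

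*Proof of Theorem 2.5.* We use the randomised graph product of Berman and Schnitger [BS92]. Let $s=\lceil\log n\rceil$, and let $G$ be given by Theorem 2.2. It has $N_0=2^{\tilde O(s^2)}$ vertices.

Put $p=s^2$, and sample $N=2^{sp}=2^{s^3}$ independent uniform tuples from $V(G)^p$. Let $G'$ have one vertex for each sample. Join two samples if they are adjacent in $G$ in at least one coordinate.

If $\varphi$ is satisfiable, then $\chi(G')\le\chi(G)^p=2^{\tilde O(s^2)}$.

Suppose that $\varphi$ is unsatisfiable. Every independent set of $G'$ lies in a product of $p$ independent sets of $G$. With $B=pN_0$, there are at most $2^B$ such products, and each has measure at most $2^{-sp}=1/N$. A given product contains at least $B$ samples with probability at most $\binom NBN^{-B}\le1/B!$. So, except with probability $2^B/B!=o(1)$, we have $\alpha(G')<B=2^{\tilde O(s^2)}$.

Finally, $\tilde O(s^2)\le(\log N)^{2/3+\varepsilon}$ for large $n$. ∎

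## 6 Conclusions

The statement one would most like to have is NP-hardness of colouring 3-colourable graphs with $N^{\varepsilon}$ colours, for some $\varepsilon>0$. Our result falls short of it in three ways.

First, our promise is not constant. The reduction works for any target graph that contains $H_t$, so the number of colours is governed by $\chi(H_t)$. We do not know of a replacement for $H_t$ whose chromatic number stays bounded as $s$ grows. If the promise is stated for the fractional chromatic number, Theorem 2.3 already achieves the constant $2+\varepsilon$.

Second, we exclude $2^{(\log N)^{1/2-\varepsilon}}$ colours rather than a power of $N$. The exponent $1/2$ comes from the $IR=\tilde O(s^2)$ entries of each table: one factor $s$ is the length of a label, and the other is the number of slow labels. Tables with $\tilde O(s)$ entries would raise this exponent to $1-\varepsilon$, and would lower the exponent in Theorem 2.5 to $1/2+\varepsilon$.

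Third, the reduction takes quasi-polynomial time when $s$ is polylogarithmic in $n$. It would be interesting to derandomise the choice of contexts far enough to obtain NP-hardness.
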